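\documentclass[letterpaper,11pt]{article}

\usepackage{amsthm}
\usepackage{amsfonts}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\ff}{\mathcal F}
\newcommand{\fa}{\mathcal A}

\title{A proof that $\chi$ can be bounded almost halfway from $\Delta+1$ towards $\omega$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Reed conjectured that the bound $\chi \leq \lceil (1-\epsilon)(\Delta+1)+\epsilon\omega\rceil$ holds for all graphs with $\epsilon=\frac12$. Murff and Arsiwalla recently obtained $\epsilon=\frac14$. We prove the conjecture asymptotically, by showing that $\chi\leq \frac12(\Delta+1+\omega)+O((\Delta+1-\omega)^{2/3})$. Consequently every $\epsilon<\frac12$ is valid once $\Delta$ is large, and the constant $\frac12$ is best possible. We also prove that $\epsilon=\frac13$ is valid for all graphs, with no condition on $\Delta$.
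\end{abstract}

\section{Introduction}

The chromatic number $\chi$ of a graph lies between its clique number $\omega$ and $\Delta+1$, where $\Delta$ is the maximum degree. Reed conjectured that, up to rounding, it always lies in the lower half of this interval:

\begin{conjecture}[\cite{reed98}]\label{conj:reed}
For every graph, $\chi \leq \lceil \tfrac 12(\Delta+1+\omega)\rceil$.
\end{conjecture}

King \cite{kingthesis} proposed the local strengthening $\chi\le\lceil\gamma\rceil$, where
$$\gamma=\max_v \tfrac12\bigl(d(v)+1+\omega(v)\bigr)$$
and $\omega(v)$ is the size of a largest clique containing $v$. The fractional chromatic number is known to be at most $\gamma$ \cite{kingthesis,molloyrbook}.

For the chromatic number itself, progress has been measured by the values of $\epsilon$ for which one can prove
\begin{equation}\label{eq:eps}
\chi \leq \lceil (1-\epsilon)(\Delta+1) +\epsilon\omega\rceil .
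\end{equation}
Reed \cite{reed98} showed that some $\epsilon>0$ is valid for all graphs, and King and Reed \cite{kingreed} found a short proof of this. For large $\Delta$ their proof gives $\epsilon=1/(320e^6)$. This was raised to $\frac1{26}$ by Bonamy, Perrett and Postle \cite{bpp}, to $\frac1{13}$ by Delcourt and Postle \cite{dp}, and to $0.119$ by Hurley, de Joannis de Verclos and Kang \cite{hjk}, in each case for large $\Delta$. The best value we know of is due to Murff and Arsiwalla, and it needs no such restriction:

\begin{theorem}[\cite{ma}]\label{thm:quarter}
Inequality \eqref{eq:eps} holds for every graph with $\epsilon=\frac14$.
\end{theorem}

Our main result is that Conjecture \ref{conj:reed} is true up to a term of lower order.

\begin{theorem}\label{thm:main}
There is a constant $C$ such that every graph satisfies
$$\chi\le \tfrac12(\Delta+1+\omega)+C(\Delta+1-\omega)^{2/3}.$$
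\end{theorem}

\begin{corollary}\label{cor:eps}
For every $\epsilon<\frac12$ there is a $\Delta_\epsilon$ such that \eqref{eq:eps} holds for every graph with $\Delta\ge\Delta_\epsilon$.
\end{corollary}

The corollary is false for every $\epsilon>\frac12$: replacing each vertex of a $5$-cycle by a clique of size $s$ gives $\Delta+1=3s$, $\omega=2s$ and $\chi\ge 5s/2$. We derive Theorem \ref{thm:main} from an asymptotic form of King's conjecture:

\begin{theorem}\label{thm:local}
There is a $\Delta_0$ such that every graph with $\Delta\ge\Delta_0$ satisfies $\chi\le\gamma+14\Delta^{2/3}$.
\end{theorem}

These results say nothing new when $\Delta$ is small. By a separate argument we improve the constant in Theorem \ref{thm:quarter} for all graphs:

\begin{theorem}\label{thm:third}
Every graph satisfies $\chi\le\lceil\frac23(\Delta+1)+\frac13\omega\rceil$.
\end{theorem}

We do not prove Conjecture \ref{conj:reed} itself, even for large $\Delta$. Our proof of Theorem \ref{thm:local} spends extra colours on a sparse set of leftover vertices, and we have not been able to avoid this.

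\section{A proof sketch}

To prove Theorem \ref{thm:local} we take slightly more than $\gamma$ colours and colour as many vertices as possible, choosing uniformly among all ways of doing so. An uncoloured vertex $y$ sees every colour, so it sees well over $\omega(y)$ colours exactly once, and it can take any of these from the neighbour that holds it. On the other hand, the uncoloured vertices that can take the colour of a given vertex form a clique. Roughly speaking, there are more ways to move an uncoloured position away from a vertex than to move one onto it. Iterating this comparison shows that each vertex is unlikely to be uncoloured. The Local Lemma then gives a colouring whose uncoloured vertices induce a subgraph of small maximum degree.

Much of this framework appears in the recent work of Cheng and Wang on the Erd\H{o}s--Ne\v{s}et\v{r}il conjecture \cite[Section 2]{cw}. They use a random maximum partial colouring, condition on colour classes and on uncoloured vertices, count exchanges in both directions, and finish with a Local Lemma argument and extra colours. Our Lemmas \ref{lem:count} and \ref{lem:heavy} have counterparts there. Earlier relatives are the random maximum stable set used for the fractional bound \cite{molloyrbook} and Bernshteyn's application of the Lopsided Local Lemma to a uniformly random partial colouring \cite{bernshteyn}.

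The structure that Cheng and Wang extract is a complete multipartite graph whose parts are monochromatic. That is enough in the square of a line graph, but in general such a subgraph can be much larger than $\omega$. Our new step is to treat all of its vertices of one colour together. We do this by running the induction over all sets whose uncoloured vertices \emph{always} form a clique (Lemmas \ref{lem:pullback} and \ref{lem:key}). This is done in Section \ref{sec:holes}.

For Theorem \ref{thm:third} we start from a structure theorem of Murff and Arsiwalla \cite{ma}. They obtain $\frac14$ by grouping the colours in triples. Grouping them in pairs would give $\frac13$ but for a loss caused by odd cycles of length at least five, which in \cite{ma} are bounded one at a time. In Section \ref{sec:cycles} we show that the total loss telescopes along the tree underlying their construction, and is small enough to be absorbed by the rounding. The appendix contains a proof of the part of their work that we need.

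\section{Dealing with uncoloured vertices}\label{sec:holes}

In this section $G$ is a graph whose maximum degree $\Delta$ exceeds a suitable absolute constant. Set
$$\sigma=\Delta^{2/3},\qquad r=\lceil\sqrt\Delta\,\rceil\le\sigma,\qquad k=\lceil\gamma+\sigma\rceil.$$
Let $\Omega$ be the set of proper partial colourings of $G$ with colours $1,\ldots,k$ that colour as many vertices as possible. The uncoloured vertices of $\varphi\in\Omega$ are its \emph{holes}, and $U=U(\varphi)$ denotes the set of holes.

We write $u\to y$ if $u$ is a hole, $y$ is a coloured neighbour of $u$, and no other neighbour of $u$ has the colour of $y$. In this case we can \emph{swap} $u$ and $y$, giving $u$ the colour of $y$ and uncolouring $y$. The result is a member of $\Omega$ in which $y\to u$, and swapping again restores the original colouring.

By maximality, every colour appears on the neighbourhood of a hole $y$. If $s$ colours appear there exactly once then $d(y)\ge s+2(k-s)$, so
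\begin{equation}\label{eq:single}
s\ge 2k-d(y)\ge\omega(y)+2\sigma .
\end{equation}

Fix a vertex $v$, and let $B_i$ be the set of vertices at distance at most $i$ from $v$. A \emph{family} is a nonempty set $\ff$ consisting of all members of $\Omega$ that satisfy conditions of the following form:
\begin{itemize}
\item each vertex outside $B_{r+1}$ has a prescribed colour or is prescribed to be a hole;
\item for each colour in a set $J$, the entire colour class is prescribed;
\item every vertex in a set $Z$ is a hole.
\end{itemize}
We regard $J$ and $Z$ as part of the family, and call $|J|$ its \emph{level}. Probabilities and expectations refer to a uniformly random member of the family. Observe that $\ff$ is closed under every swap $u\to y$ for which $u,y\in B_{r+1}$, $u\notin Z$, and the colour of $y$ is not in $J$.

Given $\varphi\in\ff$ and a vertex $y$ with a colour outside $J$, let $f(y)$ be the number of holes $u\notin Z$ with $u\to y$. For all other vertices set $f(y)=0$.

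\begin{lemma}\label{lem:count}
If $\ff$ has level at most $r$ and $y\in B_r\setminus Z$, then
$$\Pr(y\in U)\le\frac{\E(f(y))}{\omega(y)+\sigma}.$$
\end{lemma}

\begin{proof}
Consider the pairs $(\varphi,u)$ such that $\varphi\in\ff$, $y\to u$ in $\varphi$, and $\varphi(u)\notin J$. By \eqref{eq:single}, each $\varphi$ in which $y$ is a hole lies in at least $\omega(y)+2\sigma-r\ge\omega(y)+\sigma$ such pairs. Swapping $y$ and $u$ gives a colouring $\psi\in\ff$ in which $u$ is counted by $f(y)$; note that $u\notin Z$ because $u$ is coloured in $\varphi$. The map $(\varphi,u)\mapsto(\psi,u)$ is injective, and the lemma follows.
\end{proof}

We call a set $K$ of vertices \emph{clique-like} for $\ff$ if $K\cap Z=\emptyset$ and $K\cap U(\varphi)$ is a (possibly empty) clique for every $\varphi\in\ff$. A single vertex outside $Z$ is clique-like, and so is any subset of a clique-like set. The point of the definition is that it can be pulled back through a whole colour class.

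\begin{lemma}\label{lem:pullback}
Let $K\subseteq B_r$ be clique-like for $\ff$, and let $\ff'$ be a family obtained from $\ff$ by prescribing the class $S$ of a colour $b\notin J$. Let $P$ be the set of vertices outside $Z$ that have exactly one neighbour in $S$, this neighbour being in $K$. Then $P$ is clique-like for $\ff'$.
\end{lemma}

\begin{proof}
Suppose that $u,u'\in P$ are distinct nonadjacent holes of some member of $\ff'$, and let $y,y'\in K$ be their neighbours in $S$. If $y=y'$, we can uncolour $y$ and give colour $b$ to both $u$ and $u'$, contradicting the definition of $\Omega$. So $y\ne y'$. Swap $u$ and $y$. Since $u$ and $u'$ are nonadjacent we still have $u'\to y'$, so we can swap this pair too. We obtain a member of $\ff$ in which $y$ and $y'$ are both holes. They are nonadjacent because $S$ is stable, so $K$ is not clique-like for $\ff$, a contradiction.
\end{proof}

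The clique number enters through the next lemma.

\begin{lemma}\label{lem:heavy}
Let $K\subseteq B_r$ be clique-like for $\ff$, let $\varphi\in\ff$, and let $m$ be the number of colours appearing on $\{y\in K\mid f(y)\ge2\}$. Then every $y\in K$ with $f(y)\ge1$ satisfies $\omega(y)\ge m$. In particular $m\le\Delta+1$.
\end{lemma}

\begin{proof}
Suppose $y,y'\in K$ have different colours, $f(y)\ge1$ and $f(y')\ge2$. There are distinct holes $u,u'\notin Z$ with $u\to y$ and $u'\to y'$. The two swaps affect different colour classes, so we can perform both, obtaining a member of $\ff$ in which $y$ and $y'$ are holes. Hence $y$ and $y'$ are adjacent.

Now choose one vertex of $K$ with $f\ge2$ in each of the $m$ colours. The chosen vertices form a clique, and any $y\in K$ with $f(y)\ge1$ is adjacent to all those whose colour differs from its own. Thus $y$ lies in a clique of size at least $m$.
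\end{proof}

We can now show that a clique-like set contains few holes. Define
$$\theta=\frac{\Delta+1}{\Delta+1+\sigma},\qquad q_j=\frac{3\Delta+1}{\sigma}+\Delta\theta^{\,r-j}\quad(1\le j\le r).$$
Since $\theta=(1-\theta)(\Delta+1)/\sigma$, these numbers satisfy
\begin{equation}\label{eq:rec}
q_j=\theta(q_{j+1}+1)+(1-\theta)\frac{2\Delta}{\sigma}\qquad(1\le j<r).
\end{equation}

\begin{lemma}\label{lem:key}
Let $1\le j\le r$, let $\ff$ be a family of level $j$, and let $K\subseteq B_{j+1}$ be clique-like for $\ff$ with $|K|\le\Delta$. Then $\E(|K\cap U|)\le q_j$.
\end{lemma}

\begin{proof}
We use downward induction on $j$. The case $j=r$ holds because $q_r\ge\Delta$. Let $j<r$, so that $K\subseteq B_r$, and set $M=q_{j+1}+1$. For real $t>0$ and a colour $b\notin J$, define
$$K_t=\Bigl\{y\in K\Bigm| \frac1{\omega(y)+\sigma}>t\Bigr\},\qquad X_{b,t}=\sum_{y\in K_t,\ \varphi(y)=b}f(y),$$
where $f$ is taken with respect to $\ff$. Summing Lemma \ref{lem:count} over $y\in K$ gives
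\begin{equation}\label{eq:layers}
\E(|K\cap U|)\le\int_0^\infty\sum_{b\notin J}\E(X_{b,t})\,dt .
\end{equation}

We claim that each variable $X=X_{b,t}$ satisfies
\begin{equation}\label{eq:trunc}
\E(X)\le\E(\min\{2X,M\}).
\end{equation}
It suffices to prove this after conditioning on the class $S$ of colour $b$, which gives a family $\ff'$ of level $j+1$. Apply Lemma \ref{lem:pullback} to $K_t$. The resulting set $P$ lies in $B_{j+2}$, it is clique-like for $\ff'$, and $X=|P\cap U|$ throughout $\ff'$.

Let $u\in P$ be a hole in some member of $\ff'$. Conditioning further on $u\in U$ amounts to adding $u$ to $Z$, so it gives another family of level $j+1$. In this family $X=1+|P\cap N(u)\cap U|$, because $P\cap U$ is a clique containing $u$. The set $P\cap N(u)$ is clique-like for this family and has size at most $\Delta$, so by induction the conditional expectation of $X$ is at most $M$. Therefore in $\ff'$ we have
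$$\E(X^2)=\sum_{u\in P}\Pr(u\in U)\,\E(X\mid u\in U)\le M\,\E(X),$$
where terms of probability zero are omitted. As $\min\{2X,M\}\ge 2X-X^2/M$, this proves \eqref{eq:trunc}.

Now fix $\varphi\in\ff$ and let $m$ be as in Lemma \ref{lem:heavy}. That lemma shows that every $X_{b,t}$ vanishes when $t\ge1/(m+\sigma)$. For smaller $t$, each of the $m$ colours counted there contributes at most $M$ to $\sum_b\min\{2X_{b,t},M\}$. Every vertex of $K$ with any other colour has $f\le1$, so the other colours contribute at most $2|K|\le2\Delta$ in total. Hence
$$\int_0^\infty\sum_{b\notin J}\min\{2X_{b,t},M\}\,dt\le\frac{mM+2\Delta}{m+\sigma}
=\frac{m}{m+\sigma}\,M+\frac{\sigma}{m+\sigma}\cdot\frac{2\Delta}{\sigma}.$$
Since $M\ge2\Delta/\sigma$, the right side is nondecreasing in $m$. Since $m\le\Delta+1$, it is at most $q_j$ by \eqref{eq:rec}. Taking expectations and using \eqref{eq:layers} and \eqref{eq:trunc} completes the induction.
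\end{proof}

\begin{corollary}\label{cor:tail}
In every family with $J=Z=\emptyset$, the probability that $N(v)$ contains at least $\lceil12\sigma\rceil$ holes is at most $e^{-\sigma}$.
\end{corollary}

\begin{proof}
For large $\Delta$ we have $\theta^{\,r-1}\le\exp(-\Delta^{1/6}/2)$, and so $q_1\le4\Delta^{1/3}$.

First take any family of level $0$ and any $x\in N(v)\setminus Z$. Partition the members in which $x$ is coloured according to the colour of $x$ and the class of that colour. Each part is a family of level $1$. On it we have $f(x)=|P\cap U|$, where $P\subseteq N(x)\subseteq B_2$ is the clique-like set given by Lemma \ref{lem:pullback} for $K=\{x\}$. Thus $\E(f(x))\le q_1$ by Lemma \ref{lem:key}, and Lemma \ref{lem:count} gives
$$\Pr(x\in U)\le q_1/\sigma\le4\Delta^{-1/3}.$$

Now start with $J=Z=\emptyset$ and let $T\subseteq N(v)$. Adding the vertices of $T$ to $Z$ one at a time, we find that $\Pr(T\subseteq U)\le(4\Delta^{-1/3})^{|T|}$. With $h=\lceil12\sigma\rceil$, the probability in the statement is therefore at most
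$$\binom{\Delta}{h}\bigl(4\Delta^{-1/3}\bigr)^h\le\Bigl(\frac{4e\sigma}{h}\Bigr)^h\le\Bigl(\frac e3\Bigr)^{12\sigma}\le e^{-\sigma},$$
as required.
\end{proof}

\section{Dealing with long odd cycles}\label{sec:cycles}

This section is independent of the previous one, and $\Delta$ may be small. The following lemma is the case of colour pairs in \cite[Theorem 4.1]{ma}, together with the tree constructed in its proof. We prove it in the appendix.

\begin{lemma}[Murff and Arsiwalla]\label{lem:ma}
Let $G$ be a graph with maximum degree at most $\Delta$ that is not $k$-colourable, but such that $G-x$ is $k$-colourable for every vertex $x$. Then there are a set $R\subseteq V(G)$, a tree $T$ on $R$ with root $x_0$ (not necessarily a subgraph of $G$), a partition $\fa$ of $R\setminus\{x_0\}$, and a set $L_A\subseteq R$ for each $A\in\fa$, with the following properties.
\begin{enumerate}
\item[(a)] Every vertex of $R$ lies in $L_A$ for at least $\lfloor 3k/2\rfloor-\Delta$ sets $A\in\fa$.
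\item[(b)] The vertices of each $A\in\fa$ have a common parent $b_A$ in $T$, and $W_A=A\cup\{b_A\}$ induces an odd cycle in $G$.
\item[(c)] Each $L_A$ is the disjoint union of sets $L_{A,a}$ for $a\in W_A$, and $L_{A,a}\cup L_{A,a'}$ is a clique whenever $a$ and $a'$ are adjacent.
\item[(d)] For $a\in A$, the set $L_{A,a}$ lies in the subtree of $T$ rooted at $a$.
\end{enumerate}
\end{lemma}

We would like to have $|L_A|\le\frac12\omega|A|$. This holds when $W_A$ is a triangle, but (c) allows $|L_A|=\frac58\omega|A|$ when $W_A$ is a $5$-cycle. We use (d) to show that any such excess forces the tree to branch.

\begin{lemma}\label{lem:telescope}
In the setting of Lemma \ref{lem:ma}, suppose $G$ has clique number at most $\omega$, and let $e_A=|L_A|-\frac12\omega|A|$. Then $\sum_{A\in\fa}e_A\le\frac12|R|$.
\end{lemma}

\begin{proof}
For $a\in R$ let $n_a$ be the number of vertices in the subtree rooted at $a$, and for $A\in\fa$ let $n_A=\sum_{a\in A}n_a$. The function $g(n)=\max\{n-\omega,0\}$ is nondecreasing and superadditive for $n\ge0$. We claim that for every $A\in\fa$,
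\begin{equation}\label{eq:step}
2e_A+\sum_{a\in A}g(n_a)\le g(n_A).
\end{equation}

If $e_A\le0$ this follows from superadditivity, so assume $e_A>0$. If $W_A$ were a triangle then $L_A$ would be a clique by (c), giving $e_A\le0$. Hence $|A|\ge4$. Let $a'$ be a neighbour of $b_A$ on the cycle $W_A$. The path $W_A\setminus\{a'\}$ has a perfect matching with $\frac12|A|$ edges, so (c) gives $|L_A|\le|L_{A,a'}|+\frac12\omega|A|$, that is, $|L_{A,a'}|\ge e_A$. By (c) again, $|L_{A,b_A}|\le\omega-e_A$. Using (c) and (d) we obtain
$$\sum_{a\in A}\min\{n_a,\omega\}\ \ge\ |L_A|-|L_{A,b_A}|\ \ge\ (2\omega+e_A)-(\omega-e_A)\ =\ \omega+2e_A .$$
Since $g(n_a)=n_a-\min\{n_a,\omega\}$, the left side of \eqref{eq:step} is at most $n_A-\omega\le g(n_A)$. This proves the claim.

For each $b\in R$ we have $n_b=1+\sum_{A:\,b_A=b}n_A$, and hence $\sum_{A:\,b_A=b}g(n_A)\le g(n_b)$. Summing \eqref{eq:step} over $\fa$ therefore gives
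$$2\sum_{A\in\fa}e_A+\sum_{a\in R\setminus\{x_0\}}g(n_a)\le\sum_{b\in R}g(n_b).$$
Thus $2\sum_Ae_A\le g(n_{x_0})\le|R|$.
\end{proof}

\section{Putting it together}

We need three published results. The first is the symmetric Lopsided Local Lemma of Erd\H{o}s and Spencer \cite{es}, in the form used in \cite{bernshteyn}.

\begin{lemma}\label{lem:lll}
Let $\mathcal E$ be a finite set of events, and let $d\ge1$ and $p$ satisfy $4pd\le1$. Suppose that for each $E\in\mathcal E$ there is a set $\Gamma(E)\subseteq\mathcal E$ of size at most $d$ such that the probability of $E$, conditioned on the non-occurrence of any set of events outside $\Gamma(E)$, is at most $p$ whenever it is defined. Then with positive probability no event of $\mathcal E$ occurs.
\end{lemma}

\begin{theorem}[\cite{king11}]\label{thm:king}
If $\omega>\frac23(\Delta+1)$, then some stable set meets every maximum clique.
\end{theorem}

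\begin{theorem}[\cite{reed98}]\label{thm:reed}
There are constants $a>0$ and $\Delta_1$ such that Conjecture \ref{conj:reed} holds for every graph with $\Delta\ge\Delta_1$ and $\omega\ge(1-a)\Delta$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:local}]
In the notation of Section \ref{sec:holes}, choose $\varphi$ uniformly from $\Omega$, set $h=\lceil12\sigma\rceil$, and let $E_v$ be the event that $N(v)$ contains at least $h$ holes. By Corollary \ref{cor:tail}, $E_v$ has probability at most $e^{-\sigma}$ conditioned on any possible restriction of $\varphi$ to the vertices at distance more than $r+1$ from $v$. This restriction determines $E_u$ for every $u$ at distance at least $r+3$ from $v$, and there are at most $\Delta^{r+3}$ other vertices $u$.

For large $\Delta$ we have $4e^{-\sigma}\Delta^{r+3}\le1$. So by Lemma \ref{lem:lll} there is a $\varphi\in\Omega$ whose holes induce a subgraph of maximum degree less than $h$. We colour this subgraph greedily with $h$ new colours, and conclude that
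$\chi\le k+h\le\gamma+13\sigma+2\le\gamma+14\Delta^{2/3}$.
\end{proof}

The next proof uses Theorem \ref{thm:king} in the same way as King and Reed \cite{kingreed}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $C=\max\{30,\Delta_0^{1/3}\}$ and $t=\Delta+1-\omega$. We prove that $\chi\le\omega+\frac12t+Ct^{2/3}$ by induction on the number of vertices. This is clear for edgeless graphs, so let $G$ have an edge.

Suppose $\omega>\frac23(\Delta+1)$, and extend the stable set given by Theorem \ref{thm:king} to a maximal stable set $S$. Then $G-S$ has clique number $\omega-1$ and maximum degree at most $\Delta-1$, so its value of $t$ is no larger than that of $G$. We colour $G-S$ by induction and use one more colour for $S$.

Otherwise $\Delta\le3t$. If $\Delta\ge\Delta_0$ then Theorem \ref{thm:local} gives the result, since $\gamma\le\omega+\frac12t$ and $14(3t)^{2/3}\le30t^{2/3}$. If $\Delta<\Delta_0$ then $t\le\Delta_0$, and $\chi\le\Delta+1=\omega+t\le\omega+Ct^{2/3}$.
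\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:eps}]
With $t$ as above, the right side of \eqref{eq:eps} is $\lceil\omega+(1-\epsilon)t\rceil$. If $t\ge(C/(\frac12-\epsilon))^3$ then Theorem \ref{thm:main} gives this bound. Otherwise $t$ is bounded in terms of $\epsilon$, so Theorem \ref{thm:reed} applies once $\Delta$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:third}]
Let $k=\lceil\frac23(\Delta+1)+\frac13\omega\rceil$, so that
$$\lfloor3k/2\rfloor-\Delta\ge\tfrac12(3k-1)-\Delta\ge\tfrac12(\omega+1).$$
Suppose the graph is not $k$-colourable, and apply Lemma \ref{lem:ma} to a minimal induced subgraph that is not $k$-colourable. By (a) we have $\sum_A|L_A|\ge\frac12(\omega+1)|R|$, while $\sum_A|A|=|R|-1$. Hence $\sum_Ae_A\ge\frac12(|R|+\omega)$, contradicting Lemma \ref{lem:telescope}.
\end{proof}

\appendix

\section{Proving the structure lemma}

Property (d) of Lemma \ref{lem:ma} comes from the proof of \cite[Theorem 4.1]{ma} rather than from its statement, so we include that proof in the case we need. All of the arguments in this appendix are due to Murff and Arsiwalla \cite[Sections 3 and 4]{ma}.

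\subsection{Exchanges and transfers}

Let $G$ and $k$ be as in Lemma \ref{lem:ma}. Form $\lfloor k/2\rfloor$ disjoint pairs of colours, and in each pair call one colour \emph{red} and the other \emph{blue}. A \emph{state} is a $k$-colouring of $G-x$ for some vertex $x$, its \emph{hole}. The vertices receiving the colours of one pair form a \emph{part}. A state is \emph{optimal} if, among all states, it minimizes the number of red vertices and, subject to this, the total number of edges inside parts.

Every colour appears on the neighbourhood of the hole. A part is \emph{tight} if it contains exactly two neighbours of the hole. At most $\Delta-k$ parts fail to be tight, so every state has at least $\lfloor3k/2\rfloor-\Delta$ tight parts.

\begin{lemma}\label{lem:exchange}
Let $D$ be a tight part of an optimal state with hole $x$, and let $W$ be the vertex set of the component of $G[D\cup\{x\}]$ containing $x$. Then $W$ induces an odd cycle. For each $a\in W$ there is an optimal state with hole $a$ that agrees with the given state outside $W$, and in which $D$ is replaced by $(D\cup\{x\})\setminus\{a\}$.
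\end{lemma}

\begin{proof}
Let $H=G[D\cup\{x\}]$. The two neighbours of $x$ in $H$ have different colours. Let $z$ be either one, give its colour to $x$, and uncolour $z$. The number of red vertices is unchanged, and the number of edges inside parts increases by $2-d_H(z)$. Since $z$ is now the hole, $d_H(z)\ge2$. By optimality $d_H(z)=2$, so the new state is optimal and the part is again tight. Repeating this along paths from $x$, we can make any vertex of $W$ the hole, and we see that each has degree two in $H$. So $W$ induces a cycle, which is odd because $G$ is not $k$-colourable.
\end{proof}

A \emph{cell} is the vertex set of a component of a part that is a path with an even number of vertices. In Lemma \ref{lem:exchange}, $W\setminus\{x\}$ is a cell, which we call a \emph{target} of the state. We call the passage to the state with hole $a$ an \emph{exchange} in this target. It replaces the cell $W\setminus\{x\}$ by the cell $W\setminus\{a\}$ and changes no other component of any part.

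\begin{lemma}\label{lem:transfer}
In an optimal state, let $y$ lie in a cell and let $D$ be a part not containing $y$. If every neighbour of $y$ in $D$ lies in a cell, then some cell of $D$ contains at least two neighbours of $y$.
\end{lemma}

\begin{proof}
Suppose not. Interchanging the two colours on a cell preserves the number of red vertices. By such interchanges we make $y$ and all of its neighbours in $D$ red. We then recolour $y$ with the blue colour of $D$, reducing the number of red vertices. This contradicts optimality.
\end{proof}

\subsection{Proof of Lemma \ref{lem:ma}}

Fix an optimal state $\pi_{x_0}$ with hole $x_0$, and label each of its cells by its own vertex set. When an exchange replaces a cell, the new cell inherits the label. If $\pi$ is reached from $\pi_{x_0}$ by exchanges, we write $A[\pi]$ for its cell with label $A$.

We grow a tree $T$ from $x_0$, recording for each of its vertices $y$ an optimal state $\pi_y$ with hole $y$. While some recorded state $\pi_b$ has a target whose label $A$ has not yet been selected, we select $A$ and set $b_A=b$. No earlier exchange has used this label, so $A[\pi_b]=A$. We make each $a\in A$ a child of $b$, and obtain $\pi_a$ from $\pi_b$ by an exchange in $A$. These children are new vertices of $T$, since the labels are disjoint and avoid $x_0$.

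When the process ends, let $R$ be the vertex set of $T$ and let $\fa$ be the set of selected labels. Lemma \ref{lem:exchange} gives (b). Let $L_A$ be the set of $y\in R$ for which $A[\pi_y]$ is a target of $\pi_y$. Every tight part of $\pi_y$ contains a target, whose label has been selected, so (a) holds.

For $y\in R$ and $A\in\fa$, let $p_A(y)=a$ if $y$ lies in the subtree rooted at some $a\in A$, and let $p_A(y)=b_A$ otherwise. The path from $x_0$ to $y$ uses each label at most once, so
\begin{equation}\label{eq:cells}
A[\pi_y]=W_A\setminus\{p_A(y)\}.
\end{equation}
Moreover these cells together cover $R\setminus\{y\}$, since each exchange preserves the union of the hole and the cells with labels in $\fa$. Set $L_{A,a}=\{y\in L_A\mid p_A(y)=a\}$. Then (d) holds by definition.

It remains to prove (c). Fix $A\in\fa$ and write $W$, $L$ and $p$ for $W_A$, $L_A$ and $p_A$. Note that $p(a)=a$ for every $a\in W$.

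\medskip
\noindent\emph{Claim.} Let $y\in L\setminus W$ and $z\in R\setminus\{y\}$. Let $\pi$ be $\pi_z$ or, if $z\in L$, a state obtained from $\pi_z$ by one further exchange in $A[\pi_z]$. Then $y$ has at least two neighbours in $A[\pi]$.

\medskip
Consider the part containing the cell labelled $A$. In $\pi_y$, the vertex $y$ has exactly two neighbours in this part, both in $A[\pi_y]$. By \eqref{eq:cells} at least one of them lies in $A[\pi_z]$. Since $y\notin A[\pi_z]$, the cell of $\pi_z$ containing $y$ belongs to a different part, and it is still a cell in $\pi$.

Now consider any other component of the part containing $A[\pi]$. If it has no label in $\fa$, then it is also a component in $\pi_y$, and it contains no neighbour of $y$. If it has a label $A'\in\fa$, then it is a cell which by \eqref{eq:cells} has at most one vertex outside $A'[\pi_y]$, so it contains at most one neighbour of $y$. The claim now follows from Lemma \ref{lem:transfer}.

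\medskip
Let $y\in L\setminus W$. By Lemma \ref{lem:exchange}, $y$ and the path $W\setminus\{p(y)\}$ induce a cycle. So the neighbours of $y$ on this path are precisely the two neighbours $u$ and $u'$ of $p(y)$ on $W$. The claim with $\pi=\pi_u$ shows that $y$ has two neighbours in $W\setminus\{u\}$, so $y$ is also adjacent to $p(y)$. Thus
\begin{equation}\label{eq:trace}
N(y)\cap W=\{u,\,p(y),\,u'\}.
\end{equation}

Finally, let $x,y\in L$ be distinct, with $p(x)$ and $p(y)$ equal or adjacent. We must show that $x$ and $y$ are adjacent. This is immediate if both lie in $W$, and it follows from \eqref{eq:trace} if exactly one does. Suppose neither does. By \eqref{eq:trace}, $y$ has exactly two neighbours in the target $W\setminus\{p(x)\}$ of $\pi_x$. Make one of them the hole by an exchange in this target. The only vertex entering the cell is $x$, and by the claim the new cell still contains two neighbours of $y$. Hence $x$ and $y$ are adjacent, which proves (c). \qed

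\end{document}
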